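# The twisted trace formula for test functions of optimal regularity

Claude

*Autonomous unpublished manuscript*

## Foreword

### 1. Background and results

Labesse and Waldspurger [LW] proved Arthur's noninvariant trace formula for an arbitrary twisted space $(\widetilde G,\omega)$ over a number field $F$. Their test functions are smooth, compactly supported and $\mathbf K$-finite.

The last two conditions have since been removed. The formula is now known on the space $\mathcal C$ of functions of finite level all of whose derivatives are integrable. For connected groups this is due to Finis, Lapid and Müller [FLM1, FL2]. The twisted case was taken up by Parab [P] under additional hypotheses, and completed by Müller and Wakatsuki [MuW] on the spectral side and by Wakatsuki [W] on the geometric side. These papers do not optimize the number of derivatives used.

We determine that number. Let $d$ be the dimension of $\mathfrak A_G\backslash G(F\otimes\mathbb R)$, which we assume positive. Let $\mathcal C^s$ be the space of functions of a given level that lie locally in the $L^2$-Sobolev space $H^s$, with integrable local norms. The intersection of the $\mathcal C^s$ is $\mathcal C$.

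> **Main theorem** (Theorem 6.1 and Proposition 6.3). *For $s>d/2$ the twisted trace formula holds on $\mathcal C^s$. The geometric expansion and the fine spectral expansion are absolutely convergent series, bounded by the norm of the test function, and their sums are equal. The test function acts on the discrete spectrum by an operator of trace class. For $s\le d/2$ this last assertion is false for every $\widetilde G$, once the level subgroup is small enough.*

In particular the formula holds for compactly supported functions of class $C^k$ with $k>d/2$, and for functions with $d+1$ integrable derivatives. To our knowledge the theorem is new even when $\widetilde G=G$.

Such a statement contains a bound with the correct exponent for the residual spectrum. For general $G$, the polynomial bounds of Müller [M1] and Ji [J1, J2] have larger exponents. Our method also gives the Weyl upper bound, with its sharp constant, for the whole discrete spectrum of any neat congruence locally symmetric space (Theorem 6.4). Donnelly [D] proved this for the cuspidal spectrum, and Ji [J2] for the discrete spectrum in special cases.

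There are two limitations. First, the level is fixed throughout. Second, each spectral term is an absolutely convergent integral and the series of these terms converges absolutely, but we do not prove in general that the series still converges when absolute values are put *inside* the integrals. That stronger statement is known on $\mathcal C$ [FLM1, MuW]. We obtain it for all $s>d/2$ only for the groups of Remark 6.2.

### 2. Contents of the chapters

**Part I. The geometric side.**

*Chapter 1* introduces the spaces $\mathcal C^s$, which are Wiener amalgam spaces. The exponent $d/2$ is that of Bernstein's theorem on absolutely convergent Fourier series.

*Chapter 2* shows that any positive Hölder exponent suffices on the geometric side. The division into Bruhat cells follows [FL2], and the choice of an exponent in a polytope has a counterpart in [W]. We estimate the cells by positivity, without Mellin inversion. The classes are the refined classes of [FL2, W], whose kernels go back to Chaudouard–Laumon [CL] and Hoffmann [H].

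**Part II. The spectral side.**

*Chapter 3* contains the main new point. Finis and Lapid [FL3] use functoriality to bound the logarithmic derivatives of global normalizing factors for certain groups. We prove for all groups that a one-sided bound holds after smoothing. The use of the Maass–Selberg relations here goes back to Selberg and to Müller [M1, M2]. What we add is that the real poles, whose number we cannot control, are interlaced with real zeros that compensate for them.

*Chapter 4* estimates the spectral terms. The combinatorial tools are Arthur's splitting formula and a consequence of the formula of Finis–Lapid [FL1], whose twisted version is in [MuW].

*Chapter 5* applies the untwisted trace formula to $h*h^*$. By Chapter 3 the leading spectral terms are nonnegative, so the geometric side bounds each of them.

*Chapter 6* proves the main theorem and the Weyl bound.

---

# Part I. The geometric side

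## Chapter 1. Test functions

### 1.1. Conventions

By restriction of scalars we take $F=\mathbb Q$. Unexplained notation is that of [LW]. We write $\theta=\operatorname{Ad}(\delta_0)$, and $H_Q$, $H^Q$ for the projections of $H\in\mathfrak a_0$ on $\mathfrak a_Q$, $\mathfrak a_0^Q$. For $N$ unipotent, $[N]=N(\mathbb Q)\backslash N(\mathbb A)$ has volume 1.

The trace formula sees a test function only through its integral over $\mathfrak A_G$. We therefore work on
$$\mathbf G=\mathfrak A_G\backslash G(\mathbb A),\qquad \widetilde{\mathbf G}=\mathfrak A_G\backslash\widetilde G(\mathbb A).$$
Fix an open normal subgroup $K=\prod K_p$ of $\mathbf K_f$ on which $\omega$ is trivial. Let $e_K$ be its Haar measure of mass 1, and let $[y]$ denote the Dirac mass at $y$. The manifold $\mathbf G/K$ has dimension $d$, and we give it a left-invariant metric. Sobolev norms are applied only to functions supported in a fixed compact set. Implied constants may depend on $\widetilde G$, $\omega$, $K$, on exponents, and on fixed compact sets.

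### 1.2. The spaces $\mathcal C^s$

Fix a smooth, compactly supported $\psi=\psi_\infty\otimes1_K\ge0$ of integral 1. For a right $K$-invariant function $f$ on $\widetilde{\mathbf G}$ put $f_y(u)=\psi(u)f(yu)$. This is a bi-$K$-invariant function on $\mathbf G$, and
$$f=\int_{\widetilde{\mathbf G}}[y]*f_y\,dy.\tag{1.1}$$
For $s\geq0$ let $\mathcal C^s$ be the space of those $f$ for which
$$\|f\|_s=\int_{\widetilde{\mathbf G}}\|f_y\|_{H^s}\,dy<\infty .$$
Let $0<\eta\le1$ and let $C$ be a compact neighbourhood of 1 in $\mathbf G$. Denote by $f^\sharp(y)$ the $\eta$-Hölder norm of $u\mapsto f(yu)$ on $C$, sup norm included, and put $|f|_\eta=\int f^\sharp$.

Covering a compact set by finitely many translates shows that, up to equivalence, these norms do not depend on $\psi$ or $C$. The local Sobolev inequalities give
$$|f|_\eta\ll\|f\|_s\quad(\eta<s-d/2),\qquad \|f\|_s\ll\|f\|_{W^{k,1}}\ll\|f\|_k\quad(k>s+d/2).\tag{1.2}$$
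We also have $\|[y]*f_y\|_s\ll\|f_y\|_{H^s}$. Restricting (1.1) to compact sets and regularizing, we see that smooth, compactly supported, $\mathbf K$-finite functions are dense in $\mathcal C^s$.

A *majorant of mass* $m$, on $\mathbf G$ or $\widetilde{\mathbf G}$, is a function $1_\Omega*\mu*1_\Omega$ with $\mu\ge0$ and $\int\mu=m$. Here $\Omega$ is a fixed compact, symmetric, bi-$\mathbf K$-invariant neighbourhood of 1. Left or right translations by a fixed compact set are absorbed by enlarging $\Omega$. There is a majorant $\varphi$ of mass $\ll|f|_\eta$ such that
$$\int_Cf^\sharp(c^{-1}yc)\,dc\le\varphi(y).\tag{1.3}$$
Indeed, if $f^{\sharp\sharp}$ is defined like $f^\sharp$ with a larger compact set, then $f^\sharp(c^{-1}yc)\le f^{\sharp\sharp}(c^{-1}yc')$ for all $c'\in\Omega$, and we average over $c'$.

### 1.3. A convex hull

The integral over $\mathbf K$ of a function that transforms on the left by the modulus of a parabolic subgroup $Q$ is invariant under right translations. In particular
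$$\int_{\mathbf K}e^{2\rho_Q(\mathbf H_Q(kg))}\,dk=1\qquad(g\in\mathbf G).\tag{1.4}$$

**Lemma 1.1.** *The convex hull of the points $2\rho_{Q'}$, for $Q'\supset Q$, is a neighbourhood of $\rho_Q$ in $(\mathfrak a_Q^G)^*$.*

*Proof.* It contains $0$ and a positive multiple of each element of $\widehat\Delta_Q$. As $\rho_Q$ lies in the open cone spanned by $\widehat\Delta_Q$, the point $\varepsilon\rho_Q$ is interior for small $\varepsilon>0$. The point $\rho_Q$ lies strictly between $\varepsilon\rho_Q$ and $2\rho_Q$, so it is interior too. ∎

## Chapter 2. The geometric expansion

### 2.1. Bruhat cells

For $w$ in the Weyl group, let $Q(w)$ be the smallest standard parabolic subgroup containing $w$. Given a majorant $\varphi$ on $\mathbf G$ and $H,H'\in\mathfrak a_0^G$, put
$$\Phi_w(H,H')=\iint_{[N_0]^2}\ \sum_{\gamma\in P_0(\mathbb Q)wP_0(\mathbb Q)}\varphi(e^{-H}n^{-1}\gamma n'e^{H'})\,dn\,dn'.$$

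**Lemma 2.1.** *There is $c>0$ such that, for $\varphi$ of mass 1 and all $H,H'$,*
$$\Phi_w(H,H')\ll\exp\Big(\tfrac12\langle\rho_0+w\rho_0,H\rangle+\tfrac12\langle\rho_0+w^{-1}\rho_0,H'\rangle-c\|(H-H')_{Q(w)}\|\Big).$$

*Proof.* Write $Q=Q(w)$. Unfold the integrals to $n\in(N_0\cap wN_0w^{-1})(\mathbb A)\backslash N_0(\mathbb A)$ and $n'\in N_0(\mathbb A)$. Then conjugate $n$ by $e^H$ and $n'$ by $e^{H'}$. The Jacobian is $e^{\langle\rho_0-w\rho_0,H\rangle+2\rho_0(H')}$, and the new integral depends only on $H-wH'$. Hence
$$\Phi_w(H,H')=e^{\langle\rho_0+w^{-1}\rho_0,H'\rangle}\,\Phi_w(H-wH',0).$$

Let $Q'\supset Q$ and
$$k(z)=\int_{[N_0]}\sum_{\gamma\in Q'(\mathbb Q)}1_\Omega(z^{-1}\gamma n')\,dn'.$$
Since $n'$ may be taken in a compact set, $k$ is bounded, and it vanishes unless $\mathbf H_{Q'}(z)$ is bounded. Thus $k(z)\ll e^{2\rho_{Q'}(\mathbf H_0(z))}$. Write $\varphi=\varphi_1*1_\Omega$ with $\varphi_1$ left $\mathbf K$-invariant. By (1.4),
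$$\Phi_w(Y,0)\le\int_{[N_0]}\int_{\mathbf G}\varphi_1(g)\,k(ne^Yg)\,dg\,dn\ll e^{2\rho_{Q'}(Y)}.$$
Taking weighted geometric means over $Q'$ and using Lemma 1.1, we get $\Phi_w(Y,0)\ll e^{\rho_Q(Y)-c\|Y_Q\|}$. Therefore
$$\Phi_w(H,H')\ll\exp\big(\langle\rho_0+w^{-1}\rho_0,H'\rangle+\rho_Q(H-H')-c\|(H-H')_Q\|\big).$$
Applied to $x\mapsto\varphi(x^{-1})$, this gives a second bound, with $(w,H,H')$ replaced on the right by $(w^{-1},H',H)$. The lemma is the geometric mean of the two. ∎

### 2.2. Refined classes

Let $\mathfrak O$ be the set of classes in $\widetilde G(\mathbb Q)$ for the following relation: the two elements are conjugate under $G(\overline{\mathbb Q})$, and their quasi-semisimple parts are conjugate under $G(\mathbb Q)$.

Let $\delta\in\widetilde M_P(\mathbb Q)$. The quasi-semisimple parts of the elements of $\delta N_P$ are all conjugate, rationally so for rational elements [LW, 9.2.1]. Thus $\delta N_P$ meets finitely many geometric classes. One of them meets it in a dense open set. The others lie in the boundary of that class and have smaller dimension. Consequently the rational points $y\in\delta N_P$ at which $\operatorname{Ad}(y)-1$ has maximal rank lie in a single class $I_P(\delta)\in\mathfrak O$.

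**Lemma 2.2.** *Let $\widetilde P\subset\widetilde P'$, $U=N_P\cap M_{P'}$ and $\delta\in\widetilde M_P(\mathbb Q)$. There is a nonzero polynomial $q_\delta$ on $U$, of degree bounded independently of $\delta$, such that $I_{P'}(\delta\nu)=I_P(\delta)$ for all $\nu\in U(\mathbb Q)$ with $q_\delta(\nu)\neq0$.*

*Proof.* Take a minor of $\operatorname{Ad}(\delta\nu n')-1$ of the largest size that does not vanish identically on $U\times N_{P'}$. Specialize $n'$ to a rational point at which it remains a nonzero polynomial in $\nu$. ∎

In particular induction of classes is transitive. Define
$$K_{\widetilde P,\mathfrak o}(x)=\omega(x)\sum_{\delta\in\widetilde M_P(\mathbb Q),\ I_P(\delta)=\mathfrak o}\ \int_{N_P(\mathbb A)}f(x^{-1}\delta nx)\,dn,$$
$$k^T_{\mathfrak o}(x)=\sum_{\widetilde P\supset\widetilde P_0}(-1)^{a_{\widetilde P}-a_{\widetilde G}}\sum_{\xi\in P(\mathbb Q)\backslash G(\mathbb Q)}\widehat\tau_{\widetilde P}(\mathbf H_0(\xi x)-T)\,K_{\widetilde P,\mathfrak o}(\xi x).$$
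Summing over the classes with a given quasi-semisimple part recovers the kernels of [LW, §9.1].

### 2.3. Convergence

**Proposition 2.3.** *Let $T$ be sufficiently regular, in a sense depending only on $G$. For $0<\eta\le1$,*
$$\sum_{\mathfrak o\in\mathfrak O}\int_{\mathbf X_G}|k^T_{\mathfrak o}(x)|\,dx\ll_T|f|_\eta .$$

*Proof. Reduction.* By [LW, 3.6.3, 2.11.5] we may fix standard parabolic subgroups $Q\subset R$ with $Q^+\subset R^-$. We must then integrate
$$\sum_{\mathfrak o}\Big|\sum_{\widetilde Q^+\subset\widetilde P\subset\widetilde R^-}(-1)^{a_{\widetilde P}}K_{\widetilde P,\mathfrak o}(x)\Big|$$
over the support of $F_{P_0}^Q(x,T)\,\widetilde\sigma_Q^R(\mathbf H_0(x)-T)$ in $Q(\mathbb Q)\backslash\mathbf G$. By [LW, 3.6.2, 3.6.5, 2.11.6], this support is covered by the set of $x\in P_0(\mathbb Q)\backslash\mathbf G$ for which $H=\mathbf H_0(x)$ satisfies
$$\alpha(H)\ge-c_T\ \ (\alpha\in\Delta_0^{R^-}),\qquad\|H^Q\|\le c_T,\qquad\|H_{\widetilde R^-}\|\le c_T\big(1+\|H-H_{\widetilde R^-}\|\big).\tag{2.1}$$

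For $\widetilde Q^+\subset\widetilde P_1\subset\widetilde R^-$, let $\Gamma_1$ be the set of elements of $\widetilde P_1(\mathbb Q)$ that lie in no smaller parabolic subspace containing $\widetilde Q^+$. It is the union of the cells $P_0(\mathbb Q)wP_0(\mathbb Q)\delta_0$ for which $P_1$ is the smallest $\theta$-stable parabolic subgroup containing $Q$ and $Q(w)$.

Split the sums over $\delta$ according to $\widetilde P_1$, fix $\widetilde P_1$, and call the resulting expression $A(x)$. In it, $\widetilde P$ runs from $\widetilde P_1$ to $\widetilde R^-$ and $\delta$ runs over $\Gamma_1\cap\widetilde M_P$. Put
$$m(H)=\max_O\,\min_{\alpha\in O}\alpha(H),$$
where $O$ runs over the $\theta$-orbits in $\Delta_0^{R^-}\smallsetminus\Delta_0^{P_1}$. If there are none, put $m=0$.

*Cancellation.* We claim that under (2.1), if the set $C$ defining $f^\sharp$ is large enough,
$$A(x)\ll e^{-\eta m(H)}\sum_{\widetilde P}\ \sum_{\delta\in\Gamma_1\cap\widetilde M_P}\int_{N_P(\mathbb A)}f^\sharp(x^{-1}\delta nx)\,dn.\tag{2.2}$$
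This is trivial if $P_1=R^-$. Both sides are left invariant under $P_0(\mathbb Q)N_{R^-}(\mathbb A)$, so we may take $x=e^Hc$ with $c$ in a fixed compact set.

Choose $O$ attaining the maximum. Arrange the parabolic subspaces in pairs $\widetilde P\subset\widetilde P'$ with $\Delta_0^{P'}=\Delta_0^P\sqcup O$. The two members of a pair have opposite signs. Every root $\beta$ of $U=N_P\cap M_{P'}$ satisfies $\beta(H)\ge m(H)-O(1)$. For $u\in U(\mathbb A)$ put
$$g_\delta(u)=\int_{N_{P'}(\mathbb A)}f(x^{-1}\delta nux)\,dn,$$
and define $g_\delta^\sharp$ in the same way from $f^\sharp$. We have $\Gamma_1\cap\widetilde M_{P'}=(\Gamma_1\cap\widetilde M_P)U(\mathbb Q)$. By Lemma 2.2, the contribution of the pair to $A(x)$ is at most the sum over $\delta\in\Gamma_1\cap\widetilde M_P$ of
$$\Big|\sum_{\nu\in U(\mathbb Q)}g_\delta(\nu)-\int_{U(\mathbb A)}g_\delta\Big|+2\sum_{q_\delta(\nu)=0}|g_\delta(\nu)|.\tag{2.3}$$

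Fix an open compact subgroup $K_U\subset U(\mathbb A_f)$ with $c^{-1}K_Uc\subset K$ for all our $c$. Fix a bounded fundamental domain $\mathcal F\subset U(\mathbb R)K_U$ for $U(\mathbb Q)$. For $u\in\mathcal F$ the element $x^{-1}ux$ is within $O(e^{-m(H)})$ of $K$. The first term of (2.3) is therefore at most
$$\sum_\nu\int_{\mathcal F}|g_\delta(\nu)-g_\delta(\nu u)|\,du\ll e^{-\eta m(H)}\int g_\delta^\sharp .$$

For the second term let $\mathcal B=e^HB_Ue^{-H}\times K_U$, where $B_U$ is the unit ball of $U(\mathbb R)$. Then $|g_\delta(\nu)|\le g^\sharp_\delta(u)$ for $u\in\nu\mathcal B$. Fix $u$, and let $\nu_0$ be one rational zero of $q_\delta$ in $u\mathcal B^{-1}$. For any other such zero $\nu$, the vector $\log(\nu_0^{-1}\nu)$ lies in a fixed lattice, in a box with sides $O(e^{\beta(H)})$, and on a hypersurface of bounded degree. The number of these zeros is thus $O(e^{-m(H)}\operatorname{vol}\mathcal B)$. Averaging over $u\in\nu\mathcal B$, we find that the second term of (2.3) is $\ll e^{-m(H)}\int g^\sharp_\delta$. This proves (2.2).

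*Integration.* Average over right translations of $x$ by $C$. By (1.3) this replaces $f^\sharp$ with a majorant $\varphi$ of mass $\ll|f|_\eta$, at the cost of enlarging $c_T$.

Now use the Iwasawa decomposition. In the term indexed by $\widetilde P$ we may take the unipotent component of $x$ in a compact subset of $(N_0\cap M_P)(\mathbb A)$. Conjugation by $e^{-H}$ keeps this set bounded. After enlarging $\Omega$, we may therefore let the two occurrences of this component vary independently, and average. The integral of (2.2) is then bounded by a finite sum of integrals
$$\int e^{-\eta m(H)-2\rho_0(H)}\,\Phi_w(H,\theta H)\,dH$$
over the set (2.1). Here $w$ indexes a cell of $\Gamma_1$, and $\Phi_w$ is formed with a majorant of $g\mapsto\varphi(g\delta_0)$.

Both $\rho_0-w\rho_0$ and $\rho_0-w^{-1}\rho_0$ are combinations of the roots in $\Delta_0^{Q(w)}$ with all coefficients positive [LW, 1.3.2]. Also $\rho_0(\theta H)=\rho_0(H)$. Lemma 2.1 therefore gives, on (2.1),
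$$e^{-2\rho_0(H)}\Phi_w(H,\theta H)\ll|f|_\eta\exp\big(-c'\|H^{Q(w)}\|-c'\|H-\theta H\|\big).$$
For $\alpha\in\Delta_0^{R^-}\smallsetminus\Delta_0^{P_1}$ we have $|\alpha(H)|\le m(H)+O(1+\|H-\theta H\|)$. The common kernel of these $\alpha$ and of the maps $H\mapsto H^Q$, $H^{Q(w)}$, $H-\theta H$ is $\mathfrak a_{\widetilde R^-}^{\widetilde G}$. The last inequality of (2.1) controls that direction. So the integrand is $\ll|f|_\eta\,e^{-c''\|H\|}$ with $c''>0$. ∎

**Corollary 2.4.** *Let $f\in\mathcal C^s$ with $s>d/2$. For sufficiently regular $T$, the integral $J^T_{\mathfrak o}(f)=\int k^T_{\mathfrak o}$ is a polynomial in $T$. Its value $J_{\mathfrak o}(f)$ at $T_0$ satisfies*
$$\sum_{\mathfrak o}|J_{\mathfrak o}(f)|\ll|f|_\eta\qquad(0<\eta<\min(1,s-d/2)).$$

*Proof.* Suppose first that $f$ is smooth and compactly supported. The proof of [LW, 11.1.1] uses three things: the identity [LW, 2.9.4], convergence for $\widetilde G$ and its Levi subspaces, and compatibility of the kernels with passage to a Levi subspace. The second is Proposition 2.3 and the third is transitivity of induction. So $J^T_{\mathfrak o}(f)$ is a polynomial of degree at most $\dim\mathfrak a_0^G$ in the whole range of that proposition. This extends to $\mathcal C^s$ by density and (1.2). The bound follows by interpolation from finitely many values of $T$. ∎

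---

# Part II. The spectral side

## Chapter 3. Intertwining operators

### 3.1. Recollections

For a semistandard Levi subgroup $M$, let $\Pi(M)$ be the set of $\sigma\in\Pi_{\rm disc}(M)$ with a nonzero vector fixed by $K\cap M(\mathbb A_f)$. No other $\sigma$ contributes at level $K$. Put $\Lambda_\sigma=2+\|\chi_\sigma\|$, where $\chi_\sigma$ is the infinitesimal character.

On the space of the induced representation $\boldsymbol\rho_{P,\sigma,\lambda}$, let $p_\tau$ be the finite-rank projection on the $K$-fixed vectors of $\mathbf K_\infty$-type $\tau$. Let $\|\tau\|$ be the norm of a highest weight of $\tau$. Let $\Delta=-\sum X_i^2$, where the $X_i$ form an orthonormal basis for the Cartan inner product. For imaginary $\lambda$, the operator $(1+\Delta)^{1/2}$ acts on the image of $p_\tau$ by a scalar $\kappa=\kappa(\sigma,\tau,\lambda)$, and
$$\kappa^2=\kappa(\sigma,\tau,0)^2+\|\lambda\|^2,\qquad\kappa\gg\Lambda_\sigma+\|\tau\|+\|\lambda\|.\tag{3.1}$$
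The inequality follows from the ellipticity of $\Delta$. We write $\mathsf D^a=\sum_\tau\kappa^ap_\tau$.

Let $P,Q\in\mathcal P(M)$ be adjacent along a reduced root $\beta$ that is positive for $P$. Arthur's normalization [A4] gives
$$\mathbf M_{Q|P}(\lambda)=n_\beta(\sigma,z)\,R_\beta(\sigma,z),\qquad z=\langle\lambda,\beta^\vee\rangle .$$
The first factor is a scalar, and both factors are unitary on $i\mathbb R$. There is a finite set of places $S\ni\infty$, depending only on $K$, for which the following hold uniformly in $\sigma\in\Pi(M)$.

**(N1)** We have $n_\beta=n^S_\beta\prod_{v\in S}r_{\beta,v}$. The Euler product $n_\beta^S$ is given by the Gindikin–Karpelevich formula. It satisfies $|n^S_\beta|\asymp1$ in a fixed right half-plane.

**(N2)** The function $r_{\beta,\infty}$ is a product of $O(1)$ factors $\Gamma_{\mathbb R}(cz+b)/\Gamma_{\mathbb R}(cz+b+1)$, with $\operatorname{Re}b\ge-O(1)$ and $|b|\ll\Lambda_\sigma$. For finite $p\in S$, the function $r_{\beta,p}$ is a product of $O(1)$ factors $r(p^{-cz-b})$, with $\operatorname{Re}b=O(1)$ and $r$ in a finite list of rational functions. The numbers $c>0$ lie in a finite set.

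**(N3)** On the image of $p_\tau$, the operator $R_\beta$ is a tensor product over $v\in S$. The factor at a finite $p$ is a rational function of bounded degree in some $p^{-cz}$. The factor at $\infty$ is a rational function of $z$. It has a denominator whose zeros form $O(1)$ arithmetic progressions, of length $O(1+\|\tau\|)$ and with a fixed real difference.

Statements (N1) and (N2) come from the construction in [A4, §§2–4]. One uses that Satake parameters and Langlands exponents of unitary representations are bounded, and that there are finitely many $p$-adic discrete series of a given level up to unramified twist. For (N3) see [MS, Appendix], [FLM1, §5] and [FLM2, §5].

For a meromorphic function $g$ put
$$\phi_x[g](t)=-\operatorname{Re}\frac{g'}{g}(x+it),\qquad\text{and let}\quad\mathsf p_x(t)=\frac{x}{x^2+t^2}.$$
Throughout, $x$ stays in a fixed bounded interval. We call $g$ *tame of size* $\ell$ if the integral of $|\phi_x[g]|$ over every unit interval is $\ll\ell$.

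The $r_{\beta,v}$ are tame of size 1. At a finite place, the argument of $1-ap^{-cz}$ varies by at most $2\pi$ over a period. At infinity, the logarithmic derivative of $\Gamma_{\mathbb R}(u)/\Gamma_{\mathbb R}(u+1)$ is $-\sum_{k\ge0}(-1)^k/(u+k)$.

**Lemma 3.1.** *Put $\ell=\log(2+\|\tau\|)$. There is a scalar meromorphic function $B$, of modulus 1 on $i\mathbb R$, with the following properties.*

1. *On the image of $p_\tau$, the operators $BR_\beta^{\pm1}$ are holomorphic contractions for $\operatorname{Re}z\ge0$.*
2. *$B$ is tame of size $\ell$ and has $O(1)$ zeros in any unit disc.*
3. *For fixed $x_2\geq1$, each segment $[x_2,x_2+1]+it_0$ contains a point where $-\log|B|\ll\ell$.*

*Moreover, the integral of $\|R_\beta'(\sigma,it)p_\tau\|$ over any unit interval is $\ll\ell$.*

*Proof.* Since $R_\beta(z)^{-1}=R_\beta(-\bar z)^*$, (N3) describes the poles of both operators. For each $v\in S$, form the finite Blaschke product, in $z$ or in $p^{-cz}$, that vanishes at the poles of the local factor and of its inverse in the right half-plane. At finite places we include the point $p^{-cz}=0$. Let $B$ be the product over $v$. Then (1) is the maximum principle.

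Choose the point in (3) at distance $\gg1$ from the zeros of $B$. The finite places contribute $O(1)$ to (2) and (3). An archimedean zero $\zeta$ contributes $O(1/(1+\operatorname{Re}\zeta))$, and these sum to $O(\ell)$.

On $i\mathbb R$ the operator $R_\beta^{-1}R_\beta'$ is self-adjoint. Differentiating (1) in the direction normal to the axis shows that it lies between $-\phi_0[B]$ and $\phi_0[B]$. The last assertion follows from (2). ∎

### 3.2. A one-sided bound

We call a real function $\phi$ *almost positive with parameter* $\Lambda\geq2$ if $\phi=w+e$, where $w\ge0$ is locally integrable and $e$ satisfies the following for every $t_0$.

**(a)** $\big|\int eh\big|\ll\log(\Lambda+|t_0|)\,\|h\|_{C^2}$ for all $h$ supported in $[t_0-1,t_0+1]$.

**(b)** $\int_{t_0-1}^{t_0+1}|e|\le C_\phi\log(2+|t_0|)$.

The constant in (a) must be uniform in the family of functions considered. The constant $C_\phi$ need not be.

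**Lemma 3.2.** *If $\sigma\in\Pi(M)$ is cuspidal, then $\phi_x[n_\beta(\sigma,\cdot)]$ is almost positive with parameter $\Lambda_\sigma$, uniformly in $\sigma$ and in bounded $x$.*

*Proof.* We may assume that $M$ is maximal in $G$. Write $n$ and $R$ for $n_\beta$ and $R_\beta$. As $|n(-\bar z)|=|n(z)|^{-1}$, we have $\phi_{-x}[n]=\phi_x[n]$, so we take $x\ge0$.

By the theory of lowest $\mathbf K_\infty$-types [V], the induced representation contains a type $\tau$ with $\|\tau\|\ll\Lambda_\sigma$. After shrinking $K$ independently of $\sigma$, the cuspidal part of the image of $p_\tau$ is nonzero. Let $\mathbf M(z)=n(z)R(z)$ be the intertwining operator on this space. We recall two classical consequences of the Maass–Selberg relations ([MW, IV.3]; the relations are [LW, 5.4.2]).

- There is a constant $c$, independent of $\sigma$ and $\tau$, such that for $\operatorname{Re}z\ge0$
$$\|\mathbf M(z)\|\le e^{c\operatorname{Re}z}\big(1+2\operatorname{Re}z/|\operatorname{Im}z|\big).$$
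- The poles of $\mathbf M$ in this half-plane are simple and real, say $0<a_1<\dots<a_m\le x_0$, with $x_0$ fixed. If $m>0$, there is a unitary operator $\mathbf w$ such that $\mathbf w\mathbf M(z)$ is self-adjoint for real $z$ and has positive semidefinite residues at the $a_j$.

*Interlacing.* Let $B$ be as in Lemma 3.1. Call $j$ *good* if $j<m$ and $B$ has no zero on $[a_j,a_{j+1}]$. All but $O(1)$ indices are good.

For good $j$, the operator $R$ is holomorphic and invertible on this interval. The residues of $\mathbf w\mathbf M$ at its endpoints are therefore invertible, hence positive definite. So $\mathbf w\mathbf M$ is positive definite just to the right of $a_j$, and negative definite just to the left of $a_{j+1}$. It is thus singular at some $b_j\in(a_j,a_{j+1})$, which forces $n(b_j)=0$. Put
$$D(z)=\prod_{j=1}^m\frac{z-a_j}{z+a_j}\ \prod_{j\text{ good}}\frac{z+b_j}{z-b_j},\qquad I(z)=e^{-cz}\,n(z)B(z)D(z).$$

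*The function $I$ is inner.* We have $nB=BR^{-1}\mathbf M$, so $|nB|\le\|\mathbf M\|$. Hence $I$ is holomorphic for $\operatorname{Re}z\ge0$, and $|I|=1$ on $i\mathbb R$. For large $z$ we have $|I(z)|\ll_\sigma|z|/\min(1,|\operatorname{Im}z|)$. As $\log|I|$ is subharmonic, $I$ has polynomial growth, and the Phragmén–Lindelöf principle gives $|I|\le1$.

Thus $I$ is the product of $e^{-az}$, with $a\geq0$, and a Blaschke product. Writing its zeros as $\zeta=\xi+it_\zeta$, we obtain
$$\phi_x[I](t)=a+\sum_\zeta(\mathsf p_{x+\xi}-\mathsf p_{x-\xi})(t-t_\zeta).\tag{3.2}$$

Fix $x_2$ large and take $z_1\in[x_2,x_2+1]+it_0$ as in Lemma 3.1(3). By (N1) and (N2), $-\log|n(z_1)|\ll\log(\Lambda_\sigma+|t_0|)$. Each good index contributes a factor at least 1 to $|D(z_1)|$, because $a_j<b_j$. So $|D(z_1)|\gg1$. From
$$-\log\Big|\frac{z_1-\zeta}{z_1+\bar\zeta}\Big|\ge\frac{2\xi\operatorname{Re}z_1}{|z_1+\bar\zeta|^2}$$
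we conclude that
$$\sum_{\xi<x}\frac{\xi}{1+|t_\zeta-t_0|^2}\ll-\log|I(z_1)|\ll\log(\Lambda_\sigma+|t_0|).\tag{3.3}$$

*The decomposition.* We have $\phi_x[n]=\phi_x[I]-c-\phi_x[B]-\phi_x[D]$. Let $w$ be the sum of $a$ and of the terms of (3.2) with $\xi\ge x$. These are all nonnegative. We check (a) and (b) for the rest. The terms $c$ and $\phi_x[B]$ satisfy them by Lemma 3.1.

For $h$ as in (a) and bounded $0<y<y'$,
$$\Big|\int h(t)\,(\mathsf p_{y'}-\mathsf p_y)(t-t_1)\,dt\Big|\ll\frac{(y'-y)\,\|h\|_{C^2}}{1+|t_1-t_0|^2}.\tag{3.4}$$
For $|t_1-t_0|\ge2$ this follows from $|\partial_y\mathsf p_y(t)|\le t^{-2}$. Otherwise it follows from $\widehat{\mathsf p}_y(k)=\pi e^{-y|k|}$ and $\int|k\,\widehat h(k)|\,dk\ll\|h\|_{C^2}$.

By (3.3) and (3.4), the terms of (3.2) with $\xi<x$ satisfy (a). The integral over $[t_0-1,t_0+1]$ of the absolute value of such a term is $\ll_x\xi/(1+|t_\zeta-t_0|^2)$. So they also satisfy (b).

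Finally, $\phi_x[D]$ is integrable on $\mathbb R$, which gives (b). A good index with $x\notin[a_j,b_j]$ contributes $O((b_j-a_j)\|h\|_{C^2})$ to (a), by (3.4) and $\mathsf p_{-y}=-\mathsf p_y$. These intervals are disjoint, so $\sum(b_j-a_j)\le x_0$. There remain $O(1)$ indices, each contributing a function of $L^1$-norm at most $4\pi$. ∎

**Proposition 3.3.** *For all $\sigma\in\Pi(M)$, the function*
$$\phi_\beta(\sigma,t)=-\frac{n_\beta'}{n_\beta}(\sigma,it)$$
*is almost positive with parameter $\Lambda_\sigma$, uniformly in $\sigma$.*

*Proof.* By [La], $\sigma$ is a subquotient of the representation induced from some $\sigma_1\otimes e^{\lambda_1}$. Here $\sigma_1\in\Pi(M_1)$ is cuspidal and $\lambda_1\in(\mathfrak a_{M_1}^M)^*_{\mathbb C}$. Both $\sigma$ and $\sigma_1$ are unitary, so comparing Satake parameters at one place gives $\operatorname{Re}\lambda_1=O(1)$. Comparing infinitesimal characters gives $\|\lambda_1\|+\Lambda_{\sigma_1}\ll\Lambda_\sigma$.

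By the Gindikin–Karpelevich formula we have, up to a constant factor,
$$n^S_\beta(\sigma,z)=\prod_\gamma n^S_\gamma\big(\sigma_1,\,c_\gamma z+\langle\lambda_1,\gamma^\vee\rangle\big).$$
Here $\gamma$ runs over the reduced roots of $M_1$ that restrict to positive multiples of $\beta$, and $c_\gamma>0$. Write $\langle\lambda_1,\gamma^\vee\rangle=x_\gamma+it_\gamma$. Then, almost everywhere, $\phi_\beta(\sigma,t)$ equals
$$\sum_\gamma c_\gamma\,\phi_{x_\gamma}[n_\gamma(\sigma_1,\cdot)](c_\gamma t+t_\gamma)$$
plus the contribution of the factors at $S$, which are tame of size 1. Now apply Lemma 3.2. ∎

From now on we fix decompositions $\phi_\beta=w_\beta+e_\beta$ as in the proposition. Since $\phi_{-\beta}(\sigma,-t)=\phi_\beta(\sigma,t)$, we need only use roots in one positive system for each $M$.

## Chapter 4. The spectral terms

### 4.1. The starting formula

For smooth, compactly supported, $\mathbf K$-finite $f$, Theorems 11.3.2 and 14.2.1 of [LW] give
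$$\sum_{\mathfrak o}J_{\mathfrak o}(f)=\sum_{M\in\mathcal L^G/\mathbf W^G}\ \sum_{\tilde u\in\mathbf W^{\widetilde G}(M)}\frac{1}{w^G(M)\,|\det(\tilde u-1\mid\mathfrak a_M^G/\mathfrak a_{\widetilde L}^{\widetilde G})|}\sum_{\sigma\in\Pi(M)}J_\sigma(f,\tilde u).\tag{4.1}$$
Here $\mathfrak a_{\widetilde L}^{\widetilde G}$ is the space of fixed points of $\tilde u$ in $\mathfrak a_M^G$, and
$$J_\sigma(f,\tilde u)=\int_{i(\mathfrak a_{\widetilde L}^{\widetilde G})^*}\sum_\tau\operatorname{trace}\Big(\mathcal M_{\widetilde L}^{\widetilde G}(P,\nu)\,\mathbf M_{P|\tilde uP}(\nu)\,\boldsymbol\rho_{P,\sigma,\nu}(\tilde u,f,\omega)\,p_\tau\Big)\,d\nu.\tag{4.2}$$
This vanishes unless $\tilde u$ carries $\sigma\otimes\omega$ to $\sigma$. For now the terms of (4.1) are grouped according to cuspidal data. Each group converges absolutely.

Formula (4.2) is the one reached in the proof of [LW, 14.1.8]. By the functional equations, changing $P$ to $P'$ conjugates both the first operator and the product of the next two by $\mathbf M_{P'|P}(\nu)$. So the trace does not depend on $P\in\mathcal P(M)$. If $P\subset P_1$ for some $\widetilde P_1\in\mathcal P(\widetilde L)$, then $\mathbf M_{P|\tilde uP}(\nu)=\mathbf M_{P|\tilde uP}(0)$.

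### 4.2. Separation of variables

The family defining $\mathcal M$ is the product of a scalar family, formed from the $n_\beta$, and of the family $\mathcal R$ formed from the normalized operators. Apply the splitting formula [A3, Cor. 7.4] to this product, and evaluate the scalar terms by [LW, 2.10.3]. With $it_\beta=\langle\nu,\beta^\vee\rangle$, this gives a finite sum
$$\mathcal M_{\widetilde L}^{\widetilde G}(P,\nu)=\sum_{F,\widetilde Q}c(F,\widetilde Q)\prod_{\beta\in F}\phi_\beta(\sigma,t_\beta)\ \mathcal R_{\widetilde L}^{\widetilde Q}(P,\nu).\tag{4.3}$$
In each term $F$ is a set of positive reduced roots and $\widetilde Q\in\mathcal F(\widetilde L)$. The $t_\beta$ for $\beta\in F$, together with the restriction $\nu'$ of $\nu$ to $\mathfrak a_{\widetilde L}^{\widetilde Q}$, form a system of coordinates. The terms with $\widetilde Q\in\mathcal P(\widetilde L)$ add up to
$$\sum_F\operatorname{vol}(F)\prod_{\beta\in F}\phi_\beta(\sigma,t_\beta).$$
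Here $F$ runs over all sets whose coroots project to a basis of $\mathfrak a_{\widetilde L}^{\widetilde G}$, and $\operatorname{vol}(F)>0$ is the covolume of that basis.

The conjugation argument above applies to each term of (4.3) separately. In each term we therefore choose $P\subset P_1$ with $\widetilde P_1\in\mathcal P^{\widetilde Q}(\widetilde L)$.

**Lemma 4.1.** *With this choice, $\mathcal R^{\widetilde Q}_{\widetilde L}(P,\nu)$ depends only on $\nu'$. The integral of $\|\mathcal R^{\widetilde Q}_{\widetilde L}(P,\nu)p_\tau\|$ over any unit ball in $\nu'$ is $\ll\log^r(2+\|\tau\|)$, where $r=\dim\mathfrak a_{\widetilde L}^{\widetilde Q}$.*

*Proof.* Only roots of $M_Q$ occur, which gives the first assertion.

The functions $\epsilon^{\widetilde Q}_{\widetilde P'}(\Lambda)$ in the definition of $\mathcal R^{\widetilde Q}_{\widetilde L}$ are homogeneous of degree $-r$. Apply the Euler operator in $\Lambda$, writing it in the term indexed by $\widetilde P'$ as $\sum_\alpha\langle\Lambda,\alpha^\vee\rangle\partial_{\varpi_\alpha}$, with $\alpha\in\Delta_{\widetilde P'}^{\widetilde Q}$. At $\Lambda=0$ this gives
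$$r\,\mathcal R^{\widetilde Q}_{\widetilde L}=\sum_{\widetilde Q'}(\partial_{\widetilde Q'}\mathcal R)^{\widetilde Q'}_{\widetilde L}=\sum_{\widetilde Q'}\mathcal R_{\widetilde L}^{\widetilde Q'}\cdot R_{P''|P}(\nu)^{-1}\,\partial_{\widetilde Q'}R_{P''|P}(\nu).$$
Here $\widetilde Q'\in\mathcal F(\widetilde L)$ is maximal in $\widetilde Q$, the derivative is along the positive unit vector of $(\mathfrak a_{\widetilde Q'}^{\widetilde Q})^*$, and $P''$ is any element of $\mathcal P^{Q'}(M)$. The second equality holds because operators between two parabolic subgroups of $Q'$ are constant in that direction.

The last factor has norm $\ll\sum\|R'_\beta(\sigma,it_\beta)\|$, summed over roots of $M_Q$ that do not vanish on $\mathfrak a_{\widetilde Q'}$. By induction, $\|\mathcal R^{\widetilde Q}_{\widetilde L}p_\tau\|$ is bounded by a sum of products $\prod\|R_\beta'(\sigma,it_\beta)p_\tau\|$ in which the $t_\beta$ are coordinates for $\nu'$. Lemma 3.1 completes the proof. ∎

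### 4.3. Translations

The next lemma, a variant of Herz's majorization, allows test functions without compact support.

**Lemma 4.2.** *Let $\partial$ be a differential operator in $\lambda$ with constant coefficients, and let $\varepsilon>0$. Uniformly in $\sigma$, $y\in\widetilde{\mathbf G}$ and $\lambda\in i(\mathfrak a_M^G)^*$,*
$$\|\mathsf D^{-\varepsilon}\,\big(\partial\boldsymbol\rho_{P,\sigma,\lambda}(\tilde u,y,\omega)\big)\,\mathsf D^{-\varepsilon}\|\ll1 .$$

*Proof.* Let $\Pi_j$ be the sum of the $p_\tau$ with $2^j\le1+\|\tau\|<2^{j+1}$. View a vector $\Phi$ as a function from $\mathbf K$ to $L^2(\mathbf X_M)$. On the image of $\Pi_j$ we have $\sup_k\|\Phi(k)\|\ll2^{Aj}\|\Phi\|$ for a constant $A$. If $\delta$ represents $\tilde u$, the definition in [LW, §6.1] then gives, for complex $\lambda$,
$$\|\Pi_{j'}\,\boldsymbol\rho_{P,\sigma,\lambda}(\tilde u,y,\omega)\,\Pi_j\|\ll2^{A(j+j')}\int_{\mathbf K}e^{\langle\operatorname{Re}\lambda+\rho_P,\ \mathbf H_P(\delta^{-1}ky)\rangle}\,dk.$$
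When $\operatorname{Re}\lambda+\rho_P=2\rho_{Q'}$ with $Q'\supset P$, the integral does not depend on $y$, by §1.3. By Hölder's inequality and Lemma 1.1, it is bounded in a fixed tube $\|\operatorname{Re}\lambda\|\le c$.

For imaginary $\lambda$ the operator is unitary. By the three-lines theorem, the left side is $O(1)$ for $\|\operatorname{Re}\lambda\|\le c/(1+j+j')$. Cauchy's formula then bounds the derivatives of order $k$ by $O((1+j+j')^k)$. This is summable against $2^{-\varepsilon(j+j')}$, and we conclude by (3.1). ∎

### 4.4. The basic estimate

Let $E$ be a linearly independent set of positive reduced roots of $M$. We call $E$ *full* if it is a basis of $(\mathfrak a_M^G)^*$. For $M=G$ the empty set is full. Define a positive measure on $i(\mathfrak a_M^G)^*$ by
$$dm_{\sigma,E}(\lambda)=\prod_{\beta\in E}w_\beta(\sigma,t_\beta)\,d\lambda,\qquad it_\beta=\langle\lambda,\beta^\vee\rangle.$$
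It is invariant under translation by the subspace $V_E$ on which these $t_\beta$ vanish. For a bi-$K$-invariant measure $h$ on $\mathbf G$, supported in a fixed compact set, put
$$S_E(h;a,b)^2=\sum_{\sigma\in\Pi(M)}\int\|\mathsf D^a\,\boldsymbol\rho_{P,\sigma,\lambda}(h)\,\mathsf D^b\|_{\rm HS}^2\,dm_{\sigma,E}(\lambda).$$
This does not depend on $P$.

Substitute $\phi_\beta=w_\beta+e_\beta$ in (4.3) and expand. Let $J_{\sigma,E}(f,\tilde u)$ be the part of (4.2) in which $E$ is the set of roots that carry a factor $w_\beta$.

**Proposition 4.3.** *Let $f=[y]*h_1*h_2$ with $h_1,h_2$ as above. For $\varepsilon>0$ and $b\in\mathbb R$, uniformly in $y$,*
$$\sum_\sigma|J_{\sigma,E}(f,\tilde u)|\ll S_E(\omega h_1;\varepsilon,b)\,S_E(\omega h_2;-b,2\varepsilon).$$
*For each $\sigma$, the integral and the sum over $\tau$ defining $J_{\sigma,E}$, taken with absolute values, satisfy the same bound with a constant depending on $\sigma$.*

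*Proof.* Fix $\sigma$, $\tau$ and a term of (4.3) with $F\supset E$. For all $\lambda\in i(\mathfrak a_M^G)^*$ put
$$X(\lambda)=\mathbf M_{P|\tilde uP}(0)\,\boldsymbol\rho_{P,\sigma,\lambda}(\tilde u,f,\omega).$$

Fix the $t_\beta$ for $\beta\in E$. Then $\nu$ moves inside a coset of $V_E$, with coordinates $\nu'$ and $t_\beta$ for $\beta\in F\smallsetminus E$. Cut this domain into unit boxes by a smooth partition of unity. On each box apply (a) in every variable $t_\beta$. This is possible because $\mathcal R_{\widetilde L}^{\widetilde Q}$ does not depend on these variables. Then integrate in $\nu'$ using Lemma 4.1.

By (3.1) all the logarithms that arise are $\ll\kappa^\varepsilon$. So the box contributes at most $O(\kappa^\varepsilon)$ times the supremum of the trace norms of finitely many derivatives of $p_\tau Xp_\tau$ along $V_E$. By Sobolev's inequality, that supremum is bounded by integrals of such norms over a unit neighbourhood of the box in the coset of $V_E$.

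Now sum over the boxes, integrate against $\prod_{\beta\in E}w_\beta$, and sum over $\tau$. Since $\sum_\tau\|p_\tau Yp_\tau\|_1\le\|Y\|_1$ for any operator $Y$, we obtain the bound
$$\sum_\partial\int\|\mathsf D^{-\varepsilon}\,\partial X(\lambda)\,\mathsf D^{2\varepsilon}\|_1\,dm_{\sigma,E}(\lambda),$$
where $\partial$ runs over finitely many constant-coefficient operators along $V_E$. Using (b) in place of (a) gives the same bound for the absolute integral, with a constant depending on $\sigma$.

We have $\boldsymbol\rho_\lambda(\tilde u,f,\omega)=\boldsymbol\rho_\lambda(\tilde u,y,\omega)\,\boldsymbol\rho_\lambda(\omega h_1)\,\boldsymbol\rho_\lambda(\omega h_2)$. By Leibniz's rule and Lemma 4.2, the integrand is bounded by a sum of products
$$\|\mathsf D^{\varepsilon}\,\partial_1\boldsymbol\rho_\lambda(\omega h_1)\,\mathsf D^{b}\|_{\rm HS}\ \|\mathsf D^{-b}\,\partial_2\boldsymbol\rho_\lambda(\omega h_2)\,\mathsf D^{2\varepsilon}\|_{\rm HS}.$$
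Apply the Cauchy–Schwarz inequality in $(\sigma,\lambda)$.

It remains to remove the derivatives. For $h$ supported in a fixed compact set, the Fourier transform of $\lambda\mapsto\boldsymbol\rho_\lambda(h)$ is supported in a fixed compact set. So
$$\partial\boldsymbol\rho_\lambda(h)=\int_{V_E}\boldsymbol\rho_{\lambda+\mu}(h)\,k_\partial(\mu)\,d\mu$$
for a fixed Schwartz function $k_\partial$. Translation by $\mu$ preserves $m_{\sigma,E}$ and changes $\kappa$ by a factor of at most $1+\|\mu\|$. Minkowski's inequality finishes the proof. ∎

## Chapter 5. A mean square estimate

**Theorem 5.1.** *For all $M$ and $E$, all $a,b\ge0$ and all $\varepsilon>0$,*
$$S_E(h;a,b)\ll\|h\|_{H^{a+b+\varepsilon}}$$
*for bi-$K$-invariant functions $h$ supported in a fixed compact set.*

*Proof.* For a given $E$ it is enough to treat $a=b=0$. Indeed, applying that case to $(1+\Delta)^j*h$ and $h*(1+\Delta)^j$ and interpolating gives the cases $b=0$ and $a=0$. The general case follows from
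$$\|\mathsf D^aY\mathsf D^b\|_{\rm HS}^2\le\|\mathsf D^{a+b}Y\|_{\rm HS}^2+\|Y\mathsf D^{a+b}\|_{\rm HS}^2 .$$
By Fatou's lemma we may take $h$ smooth and $\mathbf K$-finite. We argue by induction on $\dim G$, allowing all levels and all choices of the $w_\beta$.

*Suppose that $E$ is not full.* Then $E$ spans $(\mathfrak a_M^L)^*$ for a proper Levi subgroup $L$. Choose $P\subset Q\in\mathcal P(L)$. For $k,k'\in\mathbf K$, $H\in\mathfrak a_L^G$ and $l\in L(\mathbb A)^1$, put
$$h_{k,k',H}(l)=e^{\rho_Q(H)}\int_{N_Q(\mathbb A)}h(k^{-1}le^Hnk')\,dn .$$
By induction in stages, $\boldsymbol\rho_{P,\sigma,\lambda}(h)$ is the integral operator on $\mathbf K$ with operator-valued kernel
$$\int_{\mathfrak a_L^G}e^{\langle\lambda,H\rangle}\,\boldsymbol\rho^L_{P\cap L,\sigma,\lambda^L}(h_{k,k',H})\,dH.$$
Parseval's formula on $V_E=i(\mathfrak a_L^G)^*$ and the induction hypothesis for $L$ give
$$S_E(h;0,0)^2=\iiint S^L_E(h_{k,k',H};0,0)^2\,dH\,dk\,dk'\ll\iiint\|h_{k,k',H}\|^2_{H^\varepsilon}\,dH\,dk\,dk'.\tag{5.1}$$
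The last integral is $\ll\|h\|_{H^\varepsilon}^2$. For $\varepsilon=0$ and $\varepsilon=1$ this is the Cauchy–Schwarz inequality in $n$, and the other values follow by interpolation.

*Suppose that $E$ is full.* Apply (4.1), for the untwisted group $G$ and $\omega=1$, to $\varphi=h*h^*$. We have
$$|\varphi(xu)-\varphi(x)|\le\|h\|_{L^2}\,\|h(u^{-1}\,\cdot)-h\|_{L^2},$$
so $|\varphi|_\varepsilon\ll\|h\|^2_{H^\varepsilon}$. By Corollary 2.4 the geometric side $J(\varphi)$ is $O(\|h\|^2_{H^\varepsilon})$.

On the spectral side, a full set can occur only for $\tilde u=1$, and then
$$\sum_\sigma J_{\sigma,E}(\varphi,1)=\operatorname{vol}(E)\,S_E(h;0,0)^2 .$$
This is a sum of nonnegative terms. The remaining terms are absolutely summable, by Proposition 4.3 and the case already treated. We may therefore rearrange the spectral side, and we find
$$\sum_{M}\sum_{E\text{ full}}\frac{\operatorname{vol}(E)}{w^G(M)}\,S_E(h;0,0)^2=J(\varphi)+O\Big(\sum_M\sum_{E\text{ not full}}S_E(h;\varepsilon,0)\,S_E(h^*;0,2\varepsilon)\Big).\tag{5.2}$$
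The right side is $O(\|h\|^2_{H^{3\varepsilon}})$. Each term on the left is nonnegative and so obeys the same bound. Any given $M$ may be taken as the representative of its class. ∎

**Corollary 5.2.** *If $b>d/2$, then $S_E(e_K;-b,0)<\infty$.*

*Proof.* For $R\geq1$, let $h_R$ be the tensor product of $e_K$ with a nonnegative bump function of integral 1, supported within $1/(2R)$ of the identity. We may arrange that $\|h_R\|_{H^\varepsilon}\ll R^{d/2+\varepsilon}$.

A unit vector $\Phi$ in the image of $p_\tau$ satisfies $\|\boldsymbol\rho_\lambda(X)\Phi\|\le\kappa\|X\|$ for $X$ in the Lie algebra. If $\kappa\le R$, it follows that $\|\boldsymbol\rho_\lambda(h_R)\Phi\|\ge1/2$. Hence
$$\sum_\sigma\int\sum_{\tau:\ \kappa\le R}\operatorname{rank}p_\tau\ dm_{\sigma,E}\le4\,S_E(h_R;0,0)^2\ll R^{d+2\varepsilon}.$$
Sum over dyadic values of $R$. ∎

## Chapter 6. The final formula

### 6.1. Extension to $\mathcal C^s$

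**Theorem 6.1.** *Let $s>d/2$ and $f\in\mathcal C^s$.*

1. *Each of the expressions (4.2) converges absolutely, and*
$$\sum_{\mathfrak o\in\mathfrak O}|J_{\mathfrak o}(f)|+\sum_{M,\tilde u,\sigma}|J_\sigma(f,\tilde u)|\ll\|f\|_s .$$
2. *The identity (4.1) holds.*
3. *The restriction of $\widetilde{\boldsymbol\rho}(f,\omega)$ to $L^2_{\rm disc}(\mathbf X_G)$ has trace norm $\ll\|f\|_s$.*

*Proof.* The geometric bound follows from Corollary 2.4 and (1.2).

Write $s=d/2+5\varepsilon$ and $b=d/2+3\varepsilon$. Apply Proposition 4.3 to $[y]*f_y*e_K$. Theorem 5.1 gives $S_E(\omega f_y;\varepsilon,b)\ll\|f_y\|_{H^s}$. By Corollary 5.2,
$$S_E(e_K;-b,2\varepsilon)=S_E(e_K;-d/2-\varepsilon,0)<\infty.$$
Now integrate over $y$ using (1.1). The last assertion of Proposition 4.3 justifies interchanging this integral with (4.2). This proves (1).

Both sides of (4.1) are therefore continuous on $\mathcal C^s$. They agree on a dense subspace, which proves (2).

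Take $M=G$ and $E=\varnothing$. The trace norm in (3) is at most
$$\int S_\varnothing(\omega f_y;0,b)\,S_\varnothing(e_K;-b,0)\,dy\ll\|f\|_s.\qquad∎$$

**Remark 6.2.** Property (TWN+) of [FL3] says, at fixed level, that the integral of $|\phi_\beta(\sigma,\cdot)|$ over $[t_0,t_0+1]$ is $\ll\log(\Lambda_\sigma+|t_0|)$. It is proved there for inner forms of $\mathrm{GL}(n)$, for quasi-split classical groups and their similitude groups, and for $G_2$. For these groups we may take $w_\beta=0$, and (b) holds with the uniform bound $\log(\Lambda_\sigma+|t_0|)$. Assertion (1) then holds with the absolute values inside the integral and the sum over $\tau$.

### 6.2. Optimality

**Proposition 6.3.** *Let $0\le s\le d/2$. If $K$ is small enough, there is a compactly supported $f\in\mathcal C^s$ such that $\widetilde{\boldsymbol\rho}(f,\omega)$ is not of trace class on $L^2_{\rm disc}(\mathbf X_G)$.*

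*Proof.* The operator $\widetilde{\boldsymbol\rho}(\delta_0,\omega)$ is unitary and preserves the discrete spectrum. So it suffices to treat the untwisted operators $\boldsymbol\rho(h)$.

Choose a prime $p$ at which $G$ splits. Take a supercuspidal matrix coefficient of $G(\mathbb Q_p)$ that is nonzero at 1, and let $h_p$ be its restriction to the common kernel of the unramified characters. This is a compactly supported cusp form. Consider
$$h=h_\infty\otimes h_p\otimes1_{K^p},$$
with $K_p$ fixing $h_p$ and with $h_\infty$ supported in a small closed ball $B$ about 1. Then $\boldsymbol\rho(h)$ maps into the cuspidal spectrum and vanishes on its orthogonal complement.

Let $U$ be an open neighbourhood of 1 in $\mathbf G$. If $B$ and $U$ are small enough, then $U$ embeds in $\mathbf X_G$, and 1 is the only rational point of $U\operatorname{supp}(h)U^{-1}$. The compression of $\boldsymbol\rho(h)$ to $L^2(U)$ then has kernel $h(x^{-1}y)$. For smooth $h_\infty$, taking its trace gives
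$$\operatorname{vol}(U)\,|h(1)|\le\|\boldsymbol\rho(h)\|_1 .$$

Suppose that $\boldsymbol\rho(h)$ were of trace class for every $h_\infty\in H^s$ supported in $B$. The closed graph theorem would give $|h_\infty(1)|\ll\|h_\infty\|_{H^s}$ for smooth $h_\infty$. This is false for $s\le d/2$. ∎

The same proof shows that fewer than $d$ integrable derivatives do not suffice. By (1.2), $d+1$ do.

### 6.3. The Weyl upper bound

Let $K$ be any neat open compact subgroup of $G(\mathbb A_f)$. Let $Y=\mathbf X_G/\mathbf K_\infty K$, of dimension $n\geq1$. Let $\lambda_j$ be the eigenvalues of the Laplacian on $L^2(Y)$, cuspidal or residual, counted with multiplicity.

**Theorem 6.4.** *We have*
$$\limsup_{\lambda\to\infty}\ \lambda^{-n/2}\,\#\{j:\lambda_j\le\lambda\}\le\frac{\operatorname{vol}(Y)}{(4\pi)^{n/2}\,\Gamma(n/2+1)}.$$

*Proof.* We apply the preceding estimates with a subgroup of $K$ as in §1.1.

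Let $g$ be an even real Schwartz function with compactly supported Fourier transform. Let $h_R$ be the tensor product of $e_K$ with the convolution kernel of $g(\sqrt\Delta/R)$ on the symmetric space. By finite propagation speed, $h_R$ is supported within $O(1/R)$ of $\mathbf K_\infty K$. Put $\varphi_R=h_R*h_R^*$. The Plancherel formula gives $\|h_R\|_{H^a}\ll R^{a+n/2}$ and
$$\operatorname{vol}(\mathbf X_G)\,\varphi_R(1)\sim\operatorname{vol}(Y)\Big(\frac R{2\pi}\Big)^n\int_{\mathbb R^n}g(|\xi|)^2\,d\xi .$$

For $h=(1+\Delta)^j*h_R$, the integral over $N_Q$ defining $h_{k,k',H}$ is taken over a set of volume $O(1/R)$. The Cauchy–Schwarz inequality used after (5.1) therefore gains a factor $R^{-1}$. By Hölder's inequality we get, for $E$ not full,
$$S_E(h_R;a,b)\ll R^{(n-1)/2+a+b+\varepsilon}.$$
Keeping only the term $M=G$ on the left of (5.2), we find
$$\sum_jg(\sqrt{\lambda_j}/R)^2\le J(\varphi_R)+o(R^n).$$

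Suppose that the class of $\gamma$ contributes to $J(\varphi_R)$. In a faithful rational representation, the eigenvalues of $\gamma$ are algebraic integers of bounded degree, all of whose conjugates have modulus $1+O(1/R)$. For large $R$ they are roots of unity, and neatness forces them to be 1. So only unipotent classes contribute.

By [A1, §8] and [A2, §6], the unipotent contribution is $\operatorname{vol}(\mathbf X_G)\varphi_R(1)$ plus the integral of the archimedean component of $\varphi_R$ against a fixed Radon measure. This measure is carried by the nontrivial unipotent classes of $G(\mathbb R)$, which do not meet $\mathbf K_\infty$. Since $|\varphi_R|\le\varphi_R(1)$, dominated convergence gives $J(\varphi_R)\sim\operatorname{vol}(\mathbf X_G)\varphi_R(1)$.

Finally, choose $g$ with $g^2\ge1$ on $[0,1]$ and with $\int g(|\xi|)^2d\xi$ arbitrarily close to the volume of the unit ball. ∎

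For $G$ split and adjoint over $\mathbb Q$, the cusp forms alone attain this constant [LV]. For these groups the whole discrete spectrum therefore satisfies Weyl's law, and the residual spectrum contributes $o(\lambda^{n/2})$.

---

## Bibliography

[A1] J. Arthur, *A measure on the unipotent variety*, Canad. J. Math. 37 (1985).

[A2] J. Arthur, *The local behaviour of weighted orbital integrals*, Duke Math. J. 56 (1988).

[A3] J. Arthur, *The invariant trace formula I. Local theory*, J. Amer. Math. Soc. 1 (1988).

[A4] J. Arthur, *Intertwining operators and residues I. Weighted characters*, J. Funct. Anal. 84 (1989).

[CL] P.-H. Chaudouard and G. Laumon, *Sur le comptage des fibrés de Hitchin nilpotents*, J. Inst. Math. Jussieu 15 (2016).

[D] H. Donnelly, *On the cuspidal spectrum for finite volume symmetric spaces*, J. Differential Geom. 17 (1982).

[FL1] T. Finis and E. Lapid, *On the spectral side of Arthur's trace formula: combinatorial setup*, Ann. of Math. 174 (2011).

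[FL2] T. Finis and E. Lapid, *On the continuity of the geometric side of the trace formula*, Acta Math. Vietnam. 41 (2016); arXiv:1512.08753.

[FL3] T. Finis and E. Lapid, *On the analytic properties of intertwining operators I: global normalizing factors*, Bull. Iranian Math. Soc. 43 (2017); arXiv:1603.05475.

[FLM1] T. Finis, E. Lapid and W. Müller, *On the spectral side of Arthur's trace formula: absolute convergence*, Ann. of Math. 174 (2011).

[FLM2] T. Finis, E. Lapid and W. Müller, *Limit multiplicities for principal congruence subgroups of GL(n) and SL(n)*, J. Inst. Math. Jussieu 14 (2015).

[H] W. Hoffmann, *The trace formula and prehomogeneous vector spaces*, arXiv:1412.8673.

[J1] L. Ji, *The trace class conjecture for arithmetic groups*, J. Differential Geom. 48 (1998).

[J2] L. Ji, *The Weyl upper bound on the discrete spectrum of locally symmetric spaces*, J. Differential Geom. 51 (1999).

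[La] R. P. Langlands, *On the notion of an automorphic representation*, Proc. Sympos. Pure Math. 33, Part 1 (1979).

[LV] E. Lindenstrauss and A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, Geom. Funct. Anal. 17 (2007).

[LW] J.-P. Labesse and J.-L. Waldspurger, *La formule des traces tordue d'après le Friday Morning Seminar*, CRM Monograph Series 31, Amer. Math. Soc., 2013, with its erratum.

[M1] W. Müller, *The trace class conjecture in the theory of automorphic forms*, Ann. of Math. 130 (1989); *II*, Geom. Funct. Anal. 8 (1998).

[M2] W. Müller, *On the spectral side of the Arthur trace formula*, Geom. Funct. Anal. 12 (2002).

[MS] W. Müller and B. Speh, with an appendix by E. Lapid, *Absolute convergence of the spectral side of the Arthur trace formula for GL(n)*, Geom. Funct. Anal. 14 (2004).

[MuW] W. Müller and S. Wakatsuki, *On the absolute convergence of the spectral side of the twisted trace formula*, arXiv:2607.18870.

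[MW] C. Mœglin and J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press, 1995.

[P] A. Parab, *Absolute convergence of the twisted Arthur–Selberg trace formula*, Math. Z. 292 (2019); arXiv:1710.08885.

[V] D. Vogan, *Representations of real reductive Lie groups*, Birkhäuser, 1981.

[W] S. Wakatsuki, *On the continuity of the geometric side of the twisted trace formula*, arXiv:2611.19744.
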